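# The lifetime of oscillons in an expanding universe

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a small Hubble constant $H>0$, we study the one-dimensional oscillon equation
$$\partial_{tt}u+H\partial_tu-e^{-2Ht}\partial_{xx}u+u-f(u)=0,$$
where $f(u)=u^3$, or $f(u)=u^3+O(u^5)$ is a generic odd polynomial. We follow even solutions that start near a small oscillon through their whole life. They drift along a family of oscillons of decreasing amplitude $\varepsilon$. At first they lose energy according to the Segur–Kruskal law, with its exact constant. Later they lose it by tunnelling to the horizon, and finally they converge to the vacuum. The logarithm of the lifetime is asymptotic to $\pi(4/H)^{1/3}$.

## 1. Introduction

Let $H>0$, and let $f(u)=u^3+O(u^5)$ be a real odd polynomial. The subject of this article is the equation
$$\partial_{tt}u+H\partial_tu-e^{-2Ht}\partial_{xx}u+V'(u)=0,\qquad V'(u)=u-f(u),\quad V(0)=0,\tag{1.1}$$
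for a scalar field in a one-dimensional expanding universe. Its small *oscillons* are long-lived solutions of the approximate form
$$u\approx c\,\varepsilon\operatorname{sech}(\varepsilon r)\cos\omega t,\qquad r=e^{Ht}x,\quad \omega=\sqrt{1-\varepsilon^2},\quad c=\sqrt{8/3}.$$
Di Plinio, Duane and Temam constructed pullback attractors for (1.1) in [3], and for its three-dimensional version in [4], with the aim of describing such structures. Their results leave open how long an oscillon lives and how it decays.

The physics literature predicts two decay mechanisms. For $H=0$, Segur and Kruskal [14] found by matched asymptotics that a higher harmonic carries energy away at a rate exponentially small in $1/\varepsilon$. For odd $f$ the rate is a constant times $e^{-2\sqrt2\pi/\varepsilon}$; see Fodor, Forgács, Horváth and Mezei [7]. Under the *adiabatic hypothesis* that the solution passes through undistorted oscillons, $\varepsilon$ then decays like $1/\log t$. For $H>0$, Farhi, Graham, Guth, Iqbal, Rosales and Stamatopoulos [6] found by a WKB argument a second loss, exponentially small in $\varepsilon^2/H$; see also [2, 9].

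The rigorous results known to us concern $H=0$, and solutions that are periodic in time, possibly in a moving frame. Such solutions with exponentially small tails were constructed in [10, 13], and small breathers are analyzed in [12]. The closest work is that of Gomide, Guardia, Seara and Zeng [8]. They computed the exponentially small obstruction to small breathers in terms of a Stokes constant. These works do not give a decay law for the Cauchy problem. Radiation damping has been proved for bound states of an external potential, starting with Soffer and Weinstein [15], but there the rate is a power of the amplitude.

We prove the adiabatic hypothesis and both decay laws for (1.1), at amplitudes $H^{5/14}\le\varepsilon\le H^{1/4}$. The two mechanisms balance at $\varepsilon\approx H^{1/3}$, and this bottleneck determines the lifetime. To our knowledge, this is the first proof that solutions of an initial value problem obey the Segur–Kruskal law.

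Section 2 formulates the problem inside the cosmological horizon and defines the Stokes constant. Section 3 states the main results and their scope. In Section 4 we construct the oscillon family with exponential accuracy. In Section 5 we prove that it is linearly stable, with constants polynomial in $1/H$; such losses are harmless against an exponentially small forcing. Sections 6 and 7 complete the proofs.

## 2. The oscillon equation inside the horizon

**Notation.** The constants $C$, and those implied by $\lesssim$, may depend on $f$, on a fixed number $\eta$, and on indices of derivatives or weights. A quantity is $O(H^\infty)$ if it is $O(H^j)$ for every $j$. The symbol $o(1)$ refers to $H\to0$, uniformly in the other variables. We write $g(y)=\int\hat g(k)e^{iky}dk$, so that products correspond to convolutions.

### 2.1. The functional setting

The lines $r=\pm1/H$ are outgoing characteristics of (1.1). Hence the solution in $I=\{|r|<1/H\}$ is determined by its data in $I$. From now on $\partial_t$ is taken at fixed $r$, and (1.1) becomes
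$$Pu=f(u),\qquad P=\partial_t^2+\mathcal D\partial_t-\partial_ra\partial_r+1,\quad \mathcal D=2Hr\partial_r+H,\quad a=1-H^2r^2.\tag{2.1}$$
We write $\mathbf u=(u,\partial_tu)$, and let $X$ be the space of even pairs in $H^1(I)\times L^2(I)$. Let $S(t)$ be the semigroup on $X$ defined by $Pu=0$.

**Lemma 2.1.** $\|S(t)\|\lesssim\min\{1,H^{-1/2}e^{-Ht/4}\}$.

*Proof.* Extend the data to $\mathbb R$ and return to the variable $x$. The Fourier transform $v(t,\xi)$ of $e^{Ht/2}u$ solves $v''+\Omega^2v=0$, with $\Omega^2=1-H^2/4+e^{-2Ht}\xi^2$. The function $\vartheta=1/\Omega$ is bounded and satisfies $0\le\vartheta'\le H\vartheta$ and $|\vartheta''|\le2H\vartheta'$. Moreover,
$$\big(\vartheta|v'|^2+\Omega|v|^2-\vartheta'\operatorname{Re}\bar vv'\big)'=-\vartheta''\operatorname{Re}\bar vv'.$$
By Gronwall's lemma, $|v'|^2+\Omega^2|v|^2$ is at most $C(\langle\xi\rangle^{-1}+e^{-Ht})$ times its initial value. This gives the uniform bound, and also the decay of the part $|\xi|\ge e^{Ht/2}$. For the other part, Bernstein's inequality on $|x|<e^{-Ht}/H$ gains a factor $H^{-1}e^{-Ht/2}$ in the squared norm. ∎

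Let $P(\mu)$ denote $P$ with $\partial_t$ replaced by $-i\mu$. For $\operatorname{Im}\mu\ge0$, the Laplace transform of $S(t)$ gives an inverse $R(\mu)$ of $P(\mu)$, with
$$\|R(\mu)\|_{L^2\to H^1}\lesssim H^{-3/2}.\tag{2.2}$$

Equation (2.1) is locally well posed in $X$. Multiplying it by $\partial_tu$ and using density, we get
$$E(\mathbf u(t_1))-E(\mathbf u(t_2))=2\int_{t_1}^{t_2}|\partial_tu(t,1/H)|^2dt,\qquad E(\mathbf u)=\int_I\Big(\frac{u_t^2+au_r^2}2+V(u)\Big)dr.\tag{2.3}$$
We call the right-hand side of this identity the *flux*. The analogous identity holds for $Pv=F$, with the additional work term $\iint Fv_t$.

We also use the static coordinates $(\tau,y)$, defined by
$$Hr=\tanh Hy,\qquad \tau=t+h(y),\qquad h(y)=H^{-1}\log\cosh Hy.$$
Then $a=\operatorname{sech}^2Hy$, $dr=a\,dy$, and
$$aP=\partial_\tau^2-\partial_y^2+1-b,\qquad b=\tanh^2Hy.\tag{2.4}$$

### 2.2. The Stokes constant

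Let $f^\star$ be the polynomial $f$ with every product replaced by the Volterra convolution $\int_0^k\Phi(k-l)\Psi(l)\,dl$. Consider
$$(\partial_\theta^2+1+k^2)\Phi=f^\star(\Phi)\quad(0<k<\sqrt8),\qquad \Phi=c\cos\theta+O(k^2).\tag{2.5}$$
Here $\Phi=\sum_{n\text{ odd}}\Phi_n(k)\cos n\theta$ is continuous in $k$, with values in the absolutely convergent cosine series. We show in Lemma 4.4 that (2.5) has a unique solution, and that the third harmonic of its right-hand side has a limit
$$\mathfrak S(f)=\lim_{k\uparrow\sqrt8}\,[f^\star(\Phi)]_3(k).$$

## 3. Main results

### 3.1. The radiation law

Set
$$\Gamma(\varepsilon)=e^{-2\sqrt2\pi/\varepsilon}+e^{-\pi\varepsilon^2/(2H)},\qquad \varepsilon_*=(4\sqrt2H)^{1/3}.$$
The two terms of $\Gamma$ are equal at $\varepsilon_*$.

**Theorem 3.1.** *Assume $\mathfrak S(f)\neq0$, and let $0<\eta\le1/100$. There are $N$ and $H_0>0$ such that the following holds for $0<H\le H_0$. There is a smooth family $\mathbf B(\theta,\varepsilon)=(B,\omega\partial_\theta B)\in X$, $2\pi$-periodic in $\theta$ and defined for $H^{5/14}\le\varepsilon\le2H^{1/4}$, with*
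$$B=c\,\varepsilon\operatorname{sech}(\varepsilon r)\cos\theta+o(\varepsilon)\quad\text{uniformly on }I.$$
*Suppose that $\|\mathbf u(0)-\mathbf B(\theta_0,\varepsilon_0)\|_X\le H^N$, where $2H^{5/14}\le\varepsilon_0\le H^{1/4}$. Then the solution of (2.1) is global. There are $T_*<\infty$ and a continuous nonincreasing function $\varepsilon(t)$ on $[0,T_*]$, with $\varepsilon(0)=\varepsilon_0+O(H)$ and $\varepsilon(T_*)=H^{5/14}$, that have the following properties. We write $\Gamma=\Gamma(\varepsilon(t))$.*

*(i) On $[0,T_*]$,*
$$E(\mathbf u(t))=\big(\tfrac83+o(1)\big)\varepsilon(t),\qquad \min_\theta\|\mathbf u(t)-\mathbf B(\theta,\varepsilon(t))\|_X\le H^{N/2}.$$
*For $t\ge H^{-N}$ the last bound improves to $\Gamma^{1/2-4\eta}$.*

*(ii) For $H^{-N}\le t\le T_*$ and $T=\Gamma^{-1/8}$, the mean radiated power satisfies*
$$\Gamma^{1+8\eta}\le\mathcal P(t):=\frac{E(\mathbf u(t))-E(\mathbf u(t+T))}T\le\Gamma^{1-8\eta}.$$

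*(iii) As long as $\varepsilon(t)\ge(1+3\eta)\varepsilon_*$,*
$$\mathcal P(t)=\Big(\frac{3\pi^2}{\sqrt8}\,\mathfrak S^2+o(1)\Big)e^{-2\sqrt2\pi/\varepsilon(t)}\qquad(t\ge H^{-N}),\tag{3.1}$$
$$\varepsilon(t)^2e^{2\sqrt2\pi/\varepsilon(t)}=(1+o(1))\Big(\varepsilon_0^2e^{2\sqrt2\pi/\varepsilon_0}+\frac{9\pi^3}8\,\mathfrak S^2\,t\Big).\tag{3.2}$$

*(iv) $\mathbf u(t)\to0$ in $X$ as $t\to\infty$.*

### 3.2. The lifetime

**Theorem 3.2.** *In Theorem 3.1, assume also that $\varepsilon_0\ge2H^{1/3}$, and put $\mathfrak L=\pi(4/H)^{1/3}$. Then*
$$E(\mathbf u(t))\ge4H^{1/3}\ \text{ for }t\le e^{(1-10\eta)\mathfrak L},\qquad E(\mathbf u(t))\le3H^{5/14}\ \text{ for }t\ge e^{(1+10\eta)\mathfrak L}.$$

Since $H^{5/14}\ll H^{1/3}$, only a vanishing fraction of the energy survives the second time. The exponent $\mathfrak L$ depends neither on $f$ nor on the initial amplitude.

### 3.3. The hypothesis on the nonlinearity

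**Proposition 3.3.** *In each degree, $\mathfrak S(f)$ is an entire function of the coefficients of $f-u^3$, and $\mathfrak S(u^3)>0$.*

Thus both theorems hold for $f=u^3$, and for an open dense set of coefficients of full measure in each degree. They hold for $f=u^3-gu^5$ for all $g$ outside a discrete set.

**Remark 3.4.** Formula (3.1) is the law derived formally in [7, (33)], with $|\nu_3|=\pi|\mathfrak S|/(2\sqrt8)$. For the model $f=u^3-u^5$ of [6], the value $\nu_3\approx-0.91$ was found numerically in [7]. We do not verify this value. In the arXiv version of [6], the tunnelling exponent is printed as $\pi\varepsilon^2/H$. The WKB integral used there is $\int_0^1\sqrt{1-s^2}\,ds=\pi/4$, which leads to the exponent in $\Gamma$.

**Remark 3.5.** The expansion is used to remove the emitted radiation, and the case $H=0$ is not covered. Neither are higher dimensions or potentials that are not even. Evenness in $x$ keeps the oscillon at the center of $I$.

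## 4. Construction of the oscillon family

In Sections 4–6, $\eta$ is fixed, $H$ is small, and $\frac12H^{5/14}\le\varepsilon\le2H^{1/4}$. In particular $\varepsilon^4\lesssim H\lesssim\varepsilon^{2.8}$. We put
$$\rho=\frac\pi{2\varepsilon},\quad \delta=e^{-\sqrt8\rho},\quad \gamma=e^{-\pi\varepsilon^2/(4H)},\quad \Delta=\delta+\gamma^{1-7\eta},$$
$$\ell=\varepsilon^{-1.01},\quad L=\varepsilon^{-1.02},\quad Y=\varepsilon/H,\quad Q=c\,\varepsilon\operatorname{sech}(\varepsilon y)\cos\theta.$$
Then $\Gamma=\delta^2+\gamma^2$, $\Delta=O(H^\infty)$ and $HL^2=o(1)$.

In this section, a cosine series $w=\sum w_n\cos n\theta$ carries the algebra norm $|w|=\sum2^n|w_n|$. We write $w_\perp=w-w_1\cos\theta$.

We work with the Fourier transform in $y$. The idea of reading off an exponentially small tail from a Volterra equation in the wavenumber comes from the formal theory of Akylas and Yang [1]. Equation (2.5) is also the Borel transform of the inner equation of [7, 8, 14].

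### 4.1. Removing the turning point

Let $\chi_0:\mathbb R\to[0,1]$ be smooth and even, equal to $1$ for $|s|\le1-2\eta$ and to $0$ for $|s|\ge1-\eta$. Define
$$\tilde b=b\cdot\Big(\chi_0(\cdot/Y)*\tfrac\varepsilon{\sqrt\pi}e^{-\varepsilon^2y^2}\Big),\qquad \nu=\varepsilon^{-2}\hat{\tilde b}.$$

**Lemma 4.1.**

*(a) On $\mathbb R$ we have $0\le\tilde b\le(1-\eta)\varepsilon^2$, $|\tilde b'|\lesssim\varepsilon H$ and $\int|\tilde b'|\lesssim\varepsilon^2$. Also $|\tilde b-b|\le\gamma^2$ for $|y|\le(1-3\eta)Y$.*

*(b) $\|\nu\|_{L^1}\lesssim1$, and $\int|\nu(l)|(e^{C|l|/\varepsilon}-1)\,dl=o(1)$ for each $C$. For some fixed $j_0$, $\|\nu^{*j_0}\|_{L^1}\le1/4$.*

*(c) $|(y^j\tilde bQ)^\wedge(k)|\lesssim H^2\varepsilon^{-2-j}e^{-\rho|k|}$.*

*Proof.* Part (a) follows from $\varepsilon Y=\varepsilon^2/H\to\infty$ and the decay of the Gaussian.

Put $\beta(s)=s^2\chi_0(s)$. For each real $C$, the function $\varepsilon^{-2}\tilde b(Ys+iC/\varepsilon)$ converges to $\beta$ in $H^1(ds)$. Hence $e^{-Cl/\varepsilon}\nu(l)-Y\hat\beta(Yl)\to0$ in $L^1$. This gives (b), because
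$$\|\widehat{\beta^j}\|_{L^1}\lesssim\|\beta^j\|_{H^1}\lesssim j(1-\eta)^{2j}.$$

For (c), shift the contour to $|\operatorname{Im}y|=2\rho$. One crosses a simple pole of $Q$, and $|\tilde b|\lesssim H^2|y|^2$ in the strip. ∎

### 4.2. A truncated problem

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For odd $n\ge1$ put
$$\chi_3(k)=\chi\Big(\frac{|k|-\sqrt8+2\varepsilon}\varepsilon\Big),\qquad \chi_n(k)=\chi\Big(\frac{|k|-\sqrt8-\sqrt\varepsilon}\varepsilon\Big)\quad(n\ne3),$$
$$m_n(k)=\frac{\chi_n(k)}{k^2+1-n^2\omega^2}.$$
The cutoff $\chi_3$ removes the resonance at $k_3=\sqrt{9\omega^2-1}$. Let $m(D)$ act on the $n$-th harmonic by the multiplier $m_n$. Let $P_0=\omega^2\partial_\theta^2-\partial_y^2+1$, and note that $P_0Q=[Q^3]_1\cos\theta$. We solve
$$w=m(D)\mathcal T(w),\qquad \mathcal T(w)=\tilde b(Q+w)+(1-\tilde b)f(Q+w)-P_0Q.\tag{4.1}$$

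The unknown $w$ is real and even in $y$, and has only odd harmonics. Its transform $\hat w$ is continuous and supported in $|k|\le\bar k:=\sqrt8+2\sqrt\varepsilon$. For $1\le K\le1/(2\varepsilon)$ we use the norm
$$\|w\|=\sup\frac{|\hat w_1|}p+\sup\frac{|\hat w_\perp|}{p_*},$$
where
$$p=(\varepsilon+|k|)^{3/2}e^{-(\rho-K)|k|},\qquad p_*=p\,\Big(1+\frac1{\varepsilon+|\sqrt8-|k||}\Big).$$
We have $|m_1|\lesssim(\varepsilon+|k|)^{-2}$, and $|m_n|\lesssim p_*/p$ for $n\ge3$. Each $k$-derivative costs at most a factor $\varepsilon^{-1}$ in these bounds. Until $K$ is fixed, all constants are independent of $K$.

*Estimates for products.* Put $g^\sharp(k)=e^{(\rho-K)k}|\hat g(k)|$, so that $(gg')^\sharp\le g^\sharp*g'^\sharp$. Define
$$e_\alpha(k)=(\varepsilon+|k|)^\alpha e^{2\min(k,0)/\varepsilon},\qquad \mathsf s(k)=\frac{1_{[2,\bar k]}(k)}{\varepsilon+|\sqrt8-k|}.$$
The explicit transforms of the powers of $\operatorname{sech}$ give $|\widehat{Q^j}|\lesssim(\varepsilon+|k|)^{j-1}e^{-\rho|k|}$. Together with Lemma 4.1, this gives on $\mathbb R$
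$$(Q^j)^\sharp\lesssim K^{-\alpha}e_{j-1-\alpha}\quad(0\le\alpha\le j-1),\qquad w^\sharp\lesssim\|w\|(e_{3/2}+\mathsf s),$$
$$(\tilde bQ)^\sharp\lesssim\varepsilon^{3.6}e_0,\qquad(\tilde bw)^\sharp\lesssim\varepsilon\|w\|e_{3/2}.$$
Furthermore,
$$e_\alpha*e_{\alpha'}\lesssim e_{\alpha+\alpha'+1}\ \text{ on }\mathbb R\quad(\alpha,\alpha'\ge0),\qquad e_\alpha*\mathsf s\lesssim e_{7/2}\ \text{ on }[0,\bar k]\quad(\alpha\ge\tfrac12).\tag{4.2}$$
To see the second bound, note that its left side is $O(e^{-1/\varepsilon})$ for $k\le1$. For $k\ge1$, use $\|\mathsf s\|_{L^1}\lesssim\log(1/\varepsilon)$ and $k-l\le|\sqrt8-l|+2\sqrt\varepsilon$. A convolution containing two factors $\mathsf s$ is $O(e^{-1/\varepsilon})$ on $[0,\bar k]$, because $\mathsf s*\mathsf s$ is supported in $[4,\infty)$.

Consequently, for $0\le k\le\bar k$ and $\|w\|\le1$,
$$\begin{aligned}
&(Q^3)^\sharp\lesssim K^{-1/2}e_{3/2},&&(Q^j)^\sharp\lesssim K^{-1/2}e_{7/2}\quad(j\ge5),\\
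&(Q^2w)^\sharp\lesssim\|w\|\min\{e_{7/2},K^{-1/2}e_{3/2}\},&&(Q^jw)^\sharp\lesssim K^{-1/2}\|w\|e_{7/2}\quad(j\ge4),\\
&(Q^jw^i)^\sharp\lesssim\|w\|^ie_{7/2}\quad(i\ge2,\ i+j\ge3),&&(\tilde bf(Q+w))^\sharp\lesssim\varepsilon e_{7/2}.
\end{aligned}\tag{4.3}$$
The same bounds hold for the corresponding multilinear expressions. In the last one, $\tilde b$ is attached to one of the factors.

The only part of (4.1) that is not small is therefore
$$\mathcal Lw=m_1(D)[(3Q^2+\tilde b)w]_1\cos\theta.$$

**Lemma 4.2.** *For small $H$, the operator $1-\mathcal L$ is invertible, with a bound independent of $K$.*

*Proof.* The operator is triangular, and its off-diagonal part is bounded by (4.3). On the first harmonic, $\mathcal L=\mathcal K+\mathcal B$, where
$$\mathcal K=m_1(D)\,6\varepsilon^2\operatorname{sech}^2\varepsilon y,\qquad\mathcal B=m_1(D)\,\tilde b.$$
Both are compact for fixed $\varepsilon$, so an a priori estimate suffices. We use the variables $z=\varepsilon y$ and $\xi=k/\varepsilon$.

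We have $0\le\varepsilon^2m_1\le1$ and $p(k-l)\le e^{6|l|/\varepsilon}p(k)$. By Lemma 4.1(b), the commutator of $\varepsilon^2m_1$ with convolution by $\nu$ has norm $o(1)$. Hence $\|\mathcal B^{j_0}\|\le1/2$.

The kernel of $\mathcal K$ is
$$\frac{\chi_1}{1+\xi^2}\cdot\frac{3(\xi-\xi')}{\sinh\frac\pi2(\xi-\xi')},$$
and $6\int_0^1(1-s)s^{3/2}ds=24/35$. Therefore, for a large fixed $R_0$,
$$|\widehat{\mathcal Kw}|+|\widehat{\mathcal Bw}|\le\big(\tfrac{24}{35}+C|\xi|^{-1}\big)\|w\|\,p\le\tfrac34\|w\|\,p\qquad(|\xi|\ge R_0).\tag{4.4}$$

Suppose that $\|w\|=1$ and $(1-\mathcal K-\mathcal B)w\to0$ along a sequence $H\to0$. Rescale $\hat w$ and $p$ so that $p(0)=1$. Then $w$ is bounded in $L^2(dz)$, and $\mathcal Bw\rightharpoonup0$, since $\varepsilon^{-2}\tilde b\to0$ locally in $z$. So every weak limit of $w$ is an even element of the kernel of $-\partial_z^2+1-6\operatorname{sech}^2z$. This kernel is spanned by the odd function $\operatorname{sech}'$, so the limit is zero.

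It follows that the transform of $w'=(1-\mathcal B)w=\mathcal Kw+o(1)$ tends to zero locally uniformly in $\xi$. By Lemma 4.1(b), the same is true of each $\mathcal B^jw'$. Now
$$w=\sum_{j<j_0}\mathcal B^jw'+\mathcal B^{j_0}w$$
gives $|\hat w|\le(\frac12+o(1))p$ for $|\xi|\le R_0$. With (4.4), this contradicts $\|w\|=1$. ∎

**Lemma 4.3.** *For a large fixed $K$, equation (4.1) has a solution that is smooth in $\varepsilon$ and satisfies, for every $j\ge0$,*
$$|w|\lesssim\varepsilon^{5/2}\langle y/\ell\rangle^{-j},\qquad|\partial_y^jw|\lesssim\varepsilon^{5/2+j},\qquad|\partial_y^j\partial_\varepsilon w|\lesssim\varepsilon^{1/2+j}.\tag{4.5}$$
*Each higher derivative in $\varepsilon$ is $O(H^{-C})$. The function $W=Q+w$ satisfies*
$$P_0W-\tilde bW-(1-\tilde b)f(W)=-g(y)\cos3\theta+O\big(H^\infty\delta\langle y/\ell\rangle^{-j}\big),\tag{4.6}$$
*where $|g|\lesssim\varepsilon\delta\langle y/\ell\rangle^{-j}$ and $\hat g=0$ on $[-2,2]$.*

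*Proof.* Let $\mathcal N=m(D)\mathcal T-\mathcal L$. By the product estimates, $\|\mathcal N(0)\|\lesssim K^{-1/2}+o(1)$. On the ball of radius $\varrho_0$, the Lipschitz constant of $\mathcal N$ is $O(K^{-1/2}+\varrho_0)+o(1)$. Fix $\varrho_0$ small, and then $K$ large. Then $(1-\mathcal L)^{-1}\mathcal N$ is a contraction that maps this ball into the ball of half the radius. Integration in $k$ gives the second bound in (4.5).

For the spatial decay, let $Z=(y/\ell)^{2j}$ and use the norm $\|w\|+\|Zw\|$. By interpolation on $k$-intervals of length $1/\ell$, it controls the intermediate powers of $y/\ell$. Commutators of $Z$ with $m(D)$ gain a factor $(\varepsilon\ell)^{-1}=o(1)$. In a difference of two products we place $Z$ on the difference factor. Thus the same Picard iterates also converge in this norm, with a bounded limit. This is the first bound.

The map in (4.1) is smooth in $(\varepsilon,\hat w)$ on continuous functions on $[-3,3]$. By the product estimates, its $\varepsilon$-derivative at fixed $w$ has norm $O(\varepsilon^{-2})$. Here we use that $\varepsilon\partial_\varepsilon\tilde b$ obeys the same upper bounds as $\tilde b$. Further derivatives cost further powers of $\varepsilon$. The implicit function theorem gives the assertions on $\varepsilon$-derivatives.

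The left side of (4.6) has harmonics $(\chi_n(D)-1)[\mathcal T(w)]_n$. Put
$$g=(1-\chi_3(D))[\mathcal T(w)]_3.$$
The transforms of $(y/\ell)^j\mathcal T(w)$ are $O(e^{-\rho|k|})$ for $|k|\le\bar k$, and $O(H^{-C}\langle k\rangle^Ce^{-(\rho-K)|k|})$ for all $k$. We integrate over the supports of $1-\chi_n$ and use $e^{-\rho\sqrt\varepsilon}=O(H^\infty)$. ∎

### 4.3. The radiation amplitude

**Lemma 4.4.** *Problem (2.5) has a unique solution. The limit $\mathfrak S(f)$ exists and is entire in the coefficients of $f-u^3$. Moreover,*
$$\hat g(k_3)=(\mathfrak S+o(1))\,\delta.$$

*Proof.* Write $\Phi=c\cos\theta+\tilde\Phi$. The equation for $\tilde\Phi$ is (4.1) for the unknown $e^{\rho k}\hat w$, with $\varepsilon=0$, $\tilde b=0$ and $0<k<\sqrt8$. The bounds (4.2) and (4.3) remain valid there; no product can contain two factors $\mathsf s$. The operator $\mathcal K$ now has the positive kernel $6(k-l)/k^2$ on $0<l<k$, and its norm is at most $24/35$.

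The contraction argument gives a solution with $|\tilde\Phi|\lesssim K^{-1/2}k^{3/2}e^{Kk}$ near $0$, for every large $K$. Taking $K=1/k$, we get $\tilde\Phi=O(k^2)$. Conversely, on an interval $[0,k_0]$ with $k_0<\sqrt8$, every solution of (2.5) lies in the ball of radius $\varrho_0$ when $K$ is large. This proves uniqueness. The argument works with or without the weights $2^n$. It is uniform on bounded sets of complex coefficients, so $\Phi$ depends holomorphically on them.

Along any sequence $H\to0$, let $\mathsf d_1(k)$ and $\mathsf d_\perp(k)$ be the upper limits of the two components of $|e^{\rho k}\hat w(k)-\tilde\Phi(k)|$. They have finite weighted norms. Fix $k\in(0,\sqrt8)$. The terms with $\tilde b$, and the parts of the convolutions with a negative argument, tend to zero. Also $e^{\rho l}\hat Q(l)\to c\cos\theta$ boundedly for $l>0$. Subtracting the two equations and using the reverse Fatou lemma, we obtain
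$$\|\mathsf d_1\|\le\tfrac{24}{35}\|\mathsf d_1\|+C\|\mathsf d_\perp\|+\epsilon'\|\mathsf d\|,\qquad\|\mathsf d_\perp\|\le\epsilon'\|\mathsf d\|,$$
with $\epsilon'=C(K^{-1/2}+\varrho_0)$ small. Hence $\mathsf d=0$.

Finally, $\chi_3(k_3)=0$, so
$$e^{\rho k_3}\hat g(k_3)=e^{\rho k_3}\widehat{f(W)}_3(k_3)+o(1).$$
Let $\varsigma>0$ be small. As in (4.2), now with $\alpha\ge1$, the terms in which some factor $\hat w$ has argument above $\sqrt8-\varsigma$ contribute $O(\varsigma)+o(1)$. The same holds for $f^\star(\Phi)$, uniformly as $k\uparrow\sqrt8$. Once these terms are removed, the factors $e^{\rho l}\hat w$ and $e^{\rho l}\hat Q$ converge in $L^1\cap L^2(-\infty,4)$; larger arguments contribute $o(1)$. Their convolutions therefore converge uniformly near $\sqrt8$, to continuous limits. Letting $\varsigma\to0$, and using $e^{-\rho k_3}=(1+O(\varepsilon))\delta$, we obtain all the remaining assertions. ∎

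### 4.4. Spatial decay and definition of the family

Let
$$A(y)=\int_0^{|y|}(\varepsilon^2-b)_+^{1/2},\qquad\tilde A(y)=\int_0^{|y|}(\varepsilon^2-\tilde b)^{1/2}.$$
Direct integration gives $A(\infty)=\pi(1-\omega)/(2H)$, so $e^{-A(\infty)}=\gamma^{1+o(1)}$.

**Lemma 4.5.** *For every $j\ge2$,*
$$|W|+|\partial_yW|\lesssim\varpi:=\varepsilon e^{-(1-\eta)\tilde A}+\varepsilon^{-2}\delta\langle y/\ell\rangle^{-j}.$$

*Proof.* Let $y_0=R_0/\varepsilon$, with $R_0$ large and fixed. The bound for $|y|\le y_0$ follows from (4.5), which also shows that $\mathsf r=\sup_{y\ge y_0}|W|/\varpi$ is finite.

For $n\ge3$, (4.6) is an oscillator equation in $y$ for $W_n$, and the total variation of its coefficient is $O(\varepsilon^2)$. The energy estimate from $y=\infty$, together with $\int|W|^2\lesssim\varepsilon$, gives
$$|W_\perp|+|\partial_yW_\perp|\lesssim(\varepsilon\mathsf r+1)\varpi.$$
For the first harmonic, on $y\ge y_0$,
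$$|(-\partial_y^2+\varepsilon^2-\tilde b)W_1|\lesssim\varepsilon^2\big((e^{-2R_0}+\varepsilon^3)\mathsf r+1\big)\varpi.$$
By Lemma 4.1(a), $(-\partial_y^2+\varepsilon^2-\tilde b)\varpi\gtrsim\varepsilon^2\varpi$. The maximum principle now yields $\mathsf r\lesssim1+(e^{-2R_0}+\varepsilon)\mathsf r$, so $\mathsf r\lesssim1$. The bound on $\partial_yW_1$ follows from the equation by interpolation. ∎

Let $\chi_*$ be a fixed smooth even cutoff, equal to $1$ for $|s|\le1-4\eta$ and to $0$ for $|s|\ge1-3\eta$. Define
$$B(\theta,r;\varepsilon)=\chi_*(y/Y)\,W(\theta+\omega h(y),y).$$
On the support of the cutoff, $\tilde A=A+o(1)$ and $a=1+o(1)$. Hence
$$|B|+|\partial_\theta B|+|\partial_rB|\lesssim\varepsilon e^{-(1-\eta)A}+\varepsilon^{-2}\delta.\tag{4.7}$$
Where the cutoff varies, $A\ge(1-16\eta/\pi-o(1))A(\infty)$, so $W$ and $\partial_yW$ are $O(H^\infty\Delta)$ there. By (2.4) and (4.6), with $\theta=\theta_0+\omega t$,
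$$\mathcal R:=PB-f(B)=-\mathsf g+O(H^\infty\Delta)\ \text{ in }L^2(I),\qquad \mathsf g=a^{-1}g(y)\cos3(\theta+\omega h)\,1_{|y|\le L}.\tag{4.8}$$

Each derivative of $B$ is $O(H^{-C})$. Interpolation therefore shows that $\partial_\theta\mathcal R$ and $\partial_\varepsilon\mathcal R$ are $O(H^\infty)$. It also shows that the derivatives of $B$ are $O(H^\infty)$ for $|y|\ge L$. By (4.5), $B$ has the form stated in Theorem 3.1, and $\mathcal E(\varepsilon)=E(\mathbf B(0,\varepsilon))$ satisfies
$$\mathcal E=\big(\tfrac83+o(1)\big)\varepsilon,\qquad\mathcal E'=\tfrac83+o(1),\qquad E(\mathbf B(\theta,\varepsilon))=\mathcal E(\varepsilon)+O(H^{-C}\Delta).\tag{4.9}$$
The last relation is the energy identity for (4.8).

## 5. Linear stability

### 5.1. The free Green function

Let $0\le\operatorname{Im}\mu\lesssim\varepsilon^2$. Let $\kappa=\sqrt{1-\mu^2}$ with $\operatorname{Re}\kappa\ge0$, defined for real $\mu$ by continuity. Consider
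$$-\varphi''+(\kappa^2-b)\varphi=0,\qquad y\ge0.$$
Let $\varphi_e$ and $\varphi_o$ be the solutions with Cauchy data $(1,0)$ and $(0,1)$. Let $\psi=\varphi_e-M\varphi_o$ be the solution asymptotic to a multiple of $e^{i\mu y}$. The Neumann Green function is
$$G_\mu(y,y')=\varphi_e(y_<)\psi(y_>)/M,\qquad y_<=\min(y,y'),\quad y_>=\max(y,y').$$
For even, compactly supported $F$,
$$e^{i\mu h}R(\mu)F=G_\mu[ae^{i\mu h}F].\tag{5.1}$$
Indeed, for $\operatorname{Im}\mu>0$ both sides decay and solve the same equation, by (2.4). The real case follows by continuity.

**Lemma 5.1.** *We have $|M-\kappa|\lesssim\sqrt H$ and $|M|\gtrsim|\kappa|+\sqrt H$. On $[0,L]$,*
$$\psi=e^{-\kappa y}\big(1+O(\varepsilon^{1/3})\big),\qquad\varphi_e=\cosh\kappa y+O(\varepsilon^{1/3}|e^{\kappa y}|),\qquad|\varphi_o|\lesssim y|e^{\kappa y}|.$$

*Proof.* Put $m_H=\sqrt{1-H^2/4}$. The function $\psi$ is a multiple of the Legendre function $\mathsf P^{\,i\mu/H}_{-1/2+im_H/H}(\tanh Hy)$. The values of that function and of its derivative at $0$, given in [5, §14.5(i)], yield
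$$M=2H\prod_\pm\frac{\mathbf\Gamma(z_\pm+3/4)}{\mathbf\Gamma(z_\pm+1/4)},\qquad z_\pm=-\frac{i(\mu\mp m_H)}{2H},$$
where $\mathbf\Gamma$ is Euler's function. For $\operatorname{Re}z\ge0$, Stirling's formula shows that each quotient equals $\sqrt z+O(\langle z\rangle^{-3/2})$ and has modulus comparable to $\langle z\rangle^{1/2}$. Since $|z_+-z_-|=m_H/H$, the bounds on $M$ follow.

Let $L'=\varepsilon^{-1.04}$. On $[0,L']$, Volterra iteration treats $b$ as a perturbation of relative size $H^2L'^4\lesssim\varepsilon$. This gives the bounds on $\varphi_e$ and $\varphi_o$. If $\operatorname{Re}\kappa\le1/L$, it gives $\varphi_o=\kappa^{-1}\sinh\kappa y+O(\varepsilon\min\{L,|\kappa|^{-1}\})$ on $[0,L]$. The bound on $\psi$ then follows from $\sqrt HL\lesssim\varepsilon^{1/3}$.

If $\operatorname{Re}\kappa>1/L$, then $|\mu|\le3$. Iteration from $L'$ gives a solution $\psi^\flat=e^{-\kappa y}(1+O(\varepsilon))$ with $\psi^\flat(0)=1$. Write $\psi=(1-\alpha)\psi^\flat+\alpha\varphi_e$. Cutting $\psi$ off near $0$ and applying (2.2) and (5.1), we find $|\psi(L')|\le H^{-C}$. So $|\alpha|\le H^{-C}|e^{-\kappa L'}|$, and $\alpha\varphi_e=O(H^\infty|e^{-\kappa y}|)$ on $[0,L]$. ∎

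In particular, for $y,y'\in[0,L]$,
$$G_\mu=\frac{e^{-\kappa|y-y'|}+e^{-\kappa(y+y')}+O(\varepsilon^{1/3})}{2M},\qquad|G_\mu(y,y')-\psi(y)G_\mu(0,y')|=|\varphi_o(y_<)\psi(y_>)|\lesssim y'.\tag{5.2}$$

### 5.2. The localized Floquet problem

Let $|\operatorname{Re}\lambda|\le\omega$ and $0\le\operatorname{Im}\lambda\lesssim\varepsilon^2$. For $U=\sum_{n\in2\mathbb Z+1}U_n(y)e^{-in\theta}$, put
$$\|U\|=\sup_{0\le y\le L}\Big(\sum|U_n(y)|^2\Big)^{1/2},\qquad\mathfrak o(U)=\int_0^{\varepsilon L}(U_1-U_{-1})\,(z\operatorname{sech}z)'\,dz,$$
where $z=\varepsilon y$. Let $\mathcal G_\lambda$ act on $U_n$ by $G_{\lambda+n\omega}$. Let $q=af'(W)1_{[0,L]}$ and $\Sigma=\operatorname{sech}^2z$. By (4.5),
$$\varepsilon^{-2}q=(4+2e^{2i\theta}+2e^{-2i\theta})\Sigma+O(\varepsilon^{3/2}\langle z\rangle^{-10})\qquad(0\le y\le L).\tag{5.3}$$

**Lemma 5.2.** *Let $\Theta=1$ if $\lambda=0$, and $\Theta=1/H$ otherwise. Then*
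$$\|U\|\lesssim\Theta\,\|U-\mathcal G_\lambda qU\|+1_{|\lambda|\le\varepsilon^2}|\mathfrak o(U)|.$$

*Proof.* Suppose that, along a sequence $H\to0$, we have $\|U\|=1$ while the right side tends to $0$. Put $F=\varepsilon^{-2}qU$ and $v=\mathcal G_\lambda qU$, so that $\|v\|\to1$. Let $\kappa_n$ be the value of $\kappa$ at $\lambda+n\omega$.

For $|n|\ge3$ we have $|\kappa_n|\gtrsim1$. By (5.2) and Minkowski's inequality, these harmonics of $v$ have total norm $O(\varepsilon)$. If $|\lambda|/\varepsilon^2\to\infty$, then $|\kappa_{\pm1}|/\varepsilon\to\infty$ and $\|v\|\to0$, which is impossible. So we may assume that
$$2\lambda/\varepsilon^2\to\Lambda,\qquad\tilde\kappa_\pm:=\kappa_{\pm1}/\varepsilon\to k_\pm,\qquad k_\pm^2=1\mp\Lambda.$$
Note that $\tilde\kappa_+^2+\tilde\kappa_-^2=2+O(\varepsilon^2)$. In the variable $z$, the functions $v_\pm=v_{\pm1}$ solve
$$-v_\pm''+(\tilde\kappa_\pm^2-\varepsilon^{-2}b)v_\pm=F_{\pm1},\qquad v_\pm'(0)=0,\tag{5.4}$$
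where $\varepsilon^{-2}b\lesssim\varepsilon^{1.6}z^2$. A subsequence converges locally to a bounded even solution of the linearized cubic Schrödinger system
$$-v_\pm''+k_\pm^2v_\pm=\Sigma(4v_\pm+2v_\mp).\tag{5.5}$$
The limit is nonzero, because (5.2) gives $\sup|v_\pm|\lesssim|v_\pm(0)|+\int z|F_{\pm1}|\,dz$.

System (5.5) has the following solutions, due to Kaup [11], which can be checked by differentiation:
$$\Psi_+=e^{-k_+z}\big((k_++\tanh z)^2,-\Sigma\big),\qquad\Psi_-=e^{-k_-z}\big(-\Sigma,(k_-+\tanh z)^2\big).$$

*Case $\Lambda\notin\{0,\pm1\}$.* Passing to the limit in (5.2), we see that $v_\pm'+k_\pm v_\pm\to0$ as $z\to\infty$. Consider a combination $\sum_\pm C_\pm(\Psi_\pm(z)+\Psi_\pm(-z))$, and assume that $\operatorname{Re}k_+\ge\operatorname{Re}k_-$, the other case being symmetric. Its first component satisfies
$$v_+'+k_+v_+=\big(2C_+k_+(k_+-1)^2+o(1)\big)e^{k_+z}.$$
The condition at infinity forces $C_+=0$, and then $C_-=0$ in the same way. In particular the two even solutions are independent, so they span all even solutions. Hence the limit vanishes, a contradiction.

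*Case $\Lambda=0$.* Now $v_++v_-$ lies in the kernel of $-\partial_z^2+1-6\Sigma$, and $v_+-v_-$ in that of $-\partial_z^2+1-2\Sigma$. So $v_\pm=\pm C\operatorname{sech}z$ with $C\ne0$. Then $\mathfrak o(U)\to C$, a contradiction.

*Case $\Lambda=1$; the case $\Lambda=-1$ is symmetric.* The even solution built from $\Psi_-$ is unbounded. The limit is therefore the threshold resonance $C(\tanh^2z,-\Sigma)$, with $C\ne0$. To exclude it we use the lower bound $|M|\gtrsim\sqrt H$, which comes from the expansion.

We return to the sequence. Testing the equation for $v_{\pm3}$ against $\Sigma^j$ gives $\int\Sigma^jv_{\pm3}\,dz=O(\varepsilon^2)$ for $j=1,2$. We also have $\|U-v\|\le H$. By (5.3), it follows that
$$\int\Sigma^jF_{\pm1}=\int\Sigma^{j+1}(4v_\pm+2v_\mp)+O(\varepsilon^{3/2}),\qquad j=0,1.$$
Multiply both equations (5.4) by $\Sigma$, add them, and use $\Sigma''=4\Sigma-6\Sigma^2$. The terms with $\Sigma^2$ cancel, and we obtain
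$$\int F_1=\int\Sigma(4v_++2v_-)+O(\varepsilon^{3/2})=O(|\tilde\kappa_+|^2+\varepsilon^{3/2}).$$
Let $\tilde M=M/\varepsilon$, taken at $\mu=\lambda+\omega$. Then $\tilde Mv_+(0)=\int\psi F_1$. Since $\psi$ is bounded, its equation gives
$$\psi=1-\tilde Mz+O\big((|\tilde\kappa_+|^2+\varepsilon^{3/2})\langle z\rangle^4\big).$$
Therefore
$$\tilde M\Big(v_+(0)+\int zF_1\Big)=O(|\tilde\kappa_+|^2+\varepsilon^{3/2}).$$
The bracket tends to $-C\int_0^\infty z(\tanh^2z)''dz=C$. But $|\tilde M|\gtrsim|\tilde\kappa_+|+\sqrt H/\varepsilon\gtrsim|\tilde\kappa_+|+\varepsilon$, and $\tilde\kappa_+\to0$. This is a contradiction. ∎

### 5.3. The linearized flow

Fix $(\theta_0,\varepsilon)$, evaluate $B$ at $\theta=\theta_0+\omega t$, and put $T_0=\pi/\omega$. Define
$$\sigma(\mathbf v,\mathbf w)=\int_I(vw_t-v_tw+v\mathcal Dw)\,dr,\qquad\mathbf Y_1=\partial_\theta\mathbf B,\quad\mathbf Y_2=\partial_\varepsilon\mathbf B.$$
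If $w$ is smooth and vanishes near $\partial I$, then
$$\frac d{dt}\sigma(\mathbf v,\mathbf w)=\int_I\big(v\,(P-f'(B))w-w\,(P-f'(B))v\big)\,dr.\tag{5.6}$$
By (4.5), $\sigma(\mathbf Y_1,\mathbf Y_2)=8/3+o(1)$. Differentiating (4.8) in the parameters, we see that $\mathbf Y_1$ and $\mathbf Y_2+t\omega'(\varepsilon)\mathbf Y_1$ solve the linearized equation up to $O(H^\infty)$.

**Lemma 5.3.** *Let $\lambda$ be as in Section 5.2, and let $\iota\in\{0,1\}$. Suppose that $(P-f'(B))v=\iota\mathsf g+\mathsf e$ on $[0,T_0]$, and that on this interval*
$$\|\mathsf e(t)\|_{L^2}+|\sigma(\mathbf v(t),\mathbf Y_2(t))|+\|\mathbf v(T_0)+e^{-i\lambda T_0}\mathbf v(0)\|_X\le\varrho.$$

*(a) If $\iota=0$, then $\sup\|\mathbf v\|_X\le H^{-C}\varrho$.*

*(b) If $\iota=1$, $\lambda=0$, $v$ is real and $\varrho=O(H^\infty\delta)$, then*
$$\frac2{T_0}\int_0^{T_0}|v_t(t,1/H)|^2dt=\Big(\frac{3\pi^2}{\sqrt8}\mathfrak S^2+o(1)\Big)\delta^2.$$

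*Proof.* Let $\varrho'$ denote any quantity bounded by $H^{-C}\varrho+O(H^\infty)\sup\|\mathbf v\|_X$. By Lemma 2.1, the operator $S(T_0)+e^{-i\lambda T_0}$ has an inverse of norm at most $H^{-C}$. After subtracting a free solution of size $\varrho'$, we may thus assume that $\mathbf v(T_0)=-e^{-i\lambda T_0}\mathbf v(0)$. Restricting $f'(B)$ to $|y|\le L$ also costs only $\varrho'$.

Expand $v=\sum_{n\text{ odd}}v_n(r)e^{-i(\lambda+n\omega)t}$, and put $U_n=e^{in\theta_0}e^{i(\lambda+n\omega)h}v_n$. By (2.2), (5.1), Parseval's identity and Lemma 2.1,
$$U=\mathcal G_\lambda(qU+\iota g\cos3\theta)+O(\varrho'),\qquad\sup\|\mathbf v\|_X\le H^{-C}(\|U\|+\iota\delta)+\varrho'.$$

Suppose that $|\lambda|\le\varepsilon^2$. Average $e^{i\lambda t}\sigma(\mathbf v,\mathbf Y_2)$ over $[0,T_0]$, and integrate the term with $v_t$ by parts. By (4.5) and $HL^2=o(1)$, on $|y|\le L$ the result pairs $e^{i\lambda t}v$ with $-2c\,(z\operatorname{sech}z)'\sin\theta$, up to an error of $L^1(dy)$ norm $o(1/\varepsilon)$. The region $|y|>L$ contributes $\varrho'$. Thus
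$$|\mathfrak o(U)|\le o(1)\|U\|+\varrho'.$$
Lemma 5.2 now gives $\|U\|\lesssim\iota\|g\|_{L^1}+\varrho'$. Absorbing the term $O(H^\infty)\sup\|\mathbf v\|_X$, we obtain (a).

In case (b), the same argument gives $\varrho'=O(H^\infty\delta)$ and $\|U\|+\|g\|_{L^1}\lesssim\varepsilon^{-0.01}\delta$. Put $F=qU+g\cos3\theta$. By the energy identity, the mean flux equals the mean work, which is
$$2\sum_nn\omega\operatorname{Im}\int_0^L\overline{F_n}\;G_{n\omega}F_n\,dy+O(H^\infty\delta^2).$$
We have $\|qU\|_{L^1_yL^2_\theta}\lesssim\varepsilon^{0.99}\delta$. Also $|G_{\pm\omega}|\lesssim1/\varepsilon$, and $|nG_{n\omega}|\lesssim1$ for $|n|\ge3$. So the terms containing $qU$ sum to $o(\delta^2)$. Finally,
$$\operatorname{Im}G_{\pm3\omega}=\pm k_3^{-1}\cos(k_3y)\cos(k_3y')+O(\varepsilon^{1/3}).$$
The mean flux is therefore $3\omega k_3^{-1}(\pi\hat g(k_3))^2+o(\delta^2)$, and Lemma 4.4 applies. ∎

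Let $S_B(t,s)$ be the propagator of $P-f'(B)$. Its coefficients have period $T_0$, and we put $\mathcal M=-S_B(T_0,0)$. Let $\Pi$ be the $\sigma$-orthogonal projection onto the span of $\mathbf Y_1,\mathbf Y_2$ at $t=0$. On this span define $\mathcal J\mathbf Y_1=\mathbf Y_1$ and $\mathcal J\mathbf Y_2=\mathbf Y_2+T_0\omega'\mathbf Y_1$.

**Proposition 5.4.** *There is $N_0$ such that, with $n_*=2\lceil H^{-N_0}\rceil$,*
$$\|S_B(t,s)\|\le H^{-C}\quad(0\le t-s\le3n_*T_0),\qquad\mathcal M^j=\mathcal J^j\Pi+O(H^\infty)\quad(n_*\le j\le3n_*).$$

*Proof.* Let $\mathcal M_\perp$ be $(1-\Pi)\mathcal M$ restricted to $\ker\Pi$. By (5.6) and the remarks after it,
$$\mathcal M=\mathcal J\oplus\mathcal M_\perp+O(H^\infty).$$
We claim that, for some $C_1$,
$$\|\mathbf z\|_X\le H^{-C_1}\|(\mathcal M_\perp-\zeta)\mathbf z\|_X\qquad(\mathbf z\in\ker\Pi,\ |\zeta|\ge1).$$
Lemma 2.1 and $|f'(B)|\lesssim\varepsilon^2$ give $\|\mathcal M^j\|\le Ce^{C\varepsilon^2j}$. This proves the claim for $|\zeta|\ge1+C'\varepsilon^2$. For the remaining $\zeta$, write $\zeta=e^{-i\lambda T_0}$ and apply Lemma 5.3(a) to $S_B(t,0)\mathbf z$. Its pairing with $\mathbf Y_2$ is $O(H^\infty)\|\mathbf z\|_X$, by (5.6).

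By continuity from $\zeta=\infty$, the resolvent of $\mathcal M_\perp$ exists on $|\zeta|\ge1$. It extends to $|\zeta|\ge1-H^{C_1}/2$, with norm at most $2H^{-C_1}$. Cauchy's formula gives
$$\|\mathcal M_\perp^j\|\le2H^{-C_1}(1-H^{C_1}/2)^j.$$
Take $N_0=C_1+1$. An error $O(H^\infty)$ remains $O(H^\infty)$ over $3n_*$ iterations. ∎

## 6. Proof of Theorems 3.1 and 3.2

### 6.1. The solution follows the family

We use a discrete form of the modulation method of [16]. The exponents $C$ below are independent of $N$, which is chosen last.

Suppose that $d_j=\|\mathbf u(t_j)-\mathbf B(\theta_j,\varepsilon_j)\|_X\le2H^N$, starting from $t_0=0$. Put $t_{j+1}=t_j+n_*\pi/\omega(\varepsilon_j)$. The difference
$$v=u-B\big(\theta_j+\omega(\varepsilon_j)(t-t_j),\cdot\,;\varepsilon_j\big)$$
solves $(P-f'(B))v=-\mathcal R+O(\|\mathbf v\|_X^2)$. For $N$ large, Proposition 5.4 and a continuity argument give
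$$\|\mathbf v(t)\|_X\le H^{-C}(d_j+\Delta)\qquad\text{for }0\le t-t_j\le3n_*T_0.\tag{6.1}$$
They also give
$$\mathbf v(t_{j+1})=\alpha_1\mathbf Y_1+\alpha_2\mathbf Y_2+O\big(H^\infty d_j+H^{-C}(d_j^2+\Delta)\big),\qquad|\alpha_i|\le H^{-C}d_j.$$
Set $(\theta_{j+1},\varepsilon_{j+1})=(\theta_j+\alpha_1,\varepsilon_j+\alpha_2)$. By Taylor's formula, $d_{j+1}\le d_j/4+H^{-C}\Delta(\varepsilon_j)$. Since $\Delta(\varepsilon_{j+1})=(1+o(1))\Delta(\varepsilon_j)$, induction yields
$$d_j\le2^{-j}H^N+2H^{-C}\Delta(\varepsilon_j).\tag{6.2}$$

Define $\varepsilon(t)$ by $\mathcal E(\varepsilon(t))=E(\mathbf u(t))$. It is continuous and nonincreasing, by (2.3) and (4.9). On $[t_j,t_{j+1}]$ it differs from $\varepsilon_j$ by at most $H^{-C}(d_j+\Delta)$. Hence $\varepsilon_j$ never exceeds $\frac32H^{1/4}$, and the iteration continues as long as $\varepsilon_j\ge\frac23H^{5/14}$. Let $T_*\le\infty$ be the first time at which $\varepsilon(t)=H^{5/14}$.

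For $j\ge1/H$, the first term in (6.2) is smaller than the second. If $N$ is large, this happens well before $t=H^{-N}$. Assertion (i) follows.

From now on $t\ge H^{-N}$. Then $Pv=O(H^{-C}\Delta)$, and $B$ vanishes near the horizon. By the linear energy identity, the flux on each interval $[t_j,t_{j+1}]$ is at most $H^{-C}\Delta^2$. Over a time $T=\Gamma^{-1/8}$, the amplitude changes by at most $H^{-C}\Delta T=O(H^\infty)$. This proves the upper bound in (ii).

### 6.2. The Segur–Kruskal regime

Assume that $\gamma^{1-7\eta}\le\delta$ at the start of the averaging interval, so that $\Delta\lesssim\delta$ throughout it. This is the case if $\varepsilon\ge(1+3\eta)\varepsilon_*$.

Move the origin of time to $t_j$. Subtract from $\mathbf v$ the combination of $\mathbf Y_1$ and $\mathbf Y_2+t\omega'\mathbf Y_1$ with initial value $\Pi\mathbf v(0)$. The result $v^\flat$ equals $u$ near the horizon, and
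$$(P-f'(B))v^\flat=\mathsf g+O(H^\infty\delta),\qquad\Pi\mathbf v^\flat(0)=0.$$

We claim that
$$\int_I\mathsf g\,\partial_\theta B\,dr=O(H^\infty\delta),\qquad\int_I\mathsf g\,\partial_\varepsilon B\,dr=O(H^\infty\delta).\tag{6.3}$$
Indeed, by the decay of $g$, the cutoff in $\mathsf g$ can be smoothed at scale $L$. Each integral then pairs $g$ with a function supported in $|y|\le L$ whose $i$-th derivative is $O(\varepsilon^i)$, for every $i$. The transform of such a function is $O(H^\infty\langle k\rangle^{-2})$ on the support of $\hat g$. This proves (6.3).

By (5.6) and (6.3), $\sigma(\mathbf v^\flat,\mathbf Y_i)=O(H^\infty\delta)$ on $[0,3n_*T_0]$ for $i=1,2$. The vectors $\mathbf z_i=(-1)^i\mathbf v^\flat(iT_0)$ satisfy
$$\mathbf z_{i+1}=\mathcal M\mathbf z_i+\mathbf g+O(H^\infty\delta),$$
where $\mathbf g$ is a fixed vector with $\|\mathbf g\|_X\le H^{-C}\delta$ and $\Pi\mathbf g=O(H^\infty\delta)$. For $n_*\le i<3n_*$, Proposition 5.4 gives
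$$\mathbf z_{i+1}-\mathbf z_i=\mathcal M^i\big((\mathcal M-1)\mathbf z_0+\mathbf g\big)+O(H^\infty\delta)=O(H^\infty\delta).$$
So Lemma 5.3(b) applies on each of these half-periods, and they cover $[t_{j+1},t_{j+2}]$. Summing over $j$ proves (3.1). Since $\mathfrak S\ne0$, it also proves the lower bound in (ii) in this regime.

The derivative of $\varepsilon^2e^{\sqrt8\pi/\varepsilon}$ is $-(\sqrt8\pi+o(1))\delta^{-2}$. By (3.1) and (4.9), over an averaging interval this quantity increases by
$$\sqrt8\pi\cdot\frac38\cdot\frac{3\pi^2}{\sqrt8}\,\mathfrak S^2\,T\,(1+o(1)).$$
Summing over consecutive intervals gives (3.2). The initial interval $[0,H^{-N}]$ is negligible, by (6.2), and so is a last incomplete interval.

### 6.3. The tunnelling regime

Assume now that $\delta<\gamma^{1-7\eta}$. Then $\Delta\le2\gamma^{1-7\eta}$ and $\gamma^{-1/4+2\eta}\le T\le\gamma^{-1/4}$. Translate the averaging interval to $[0,T]$, and freeze $\varepsilon$ at its initial value. By Section 6.1,
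$$\mathbf u(t)=\mathbf B(\theta'(t),\varepsilon'(t))+O(H^{-C}\Delta),\qquad|\varepsilon'-\varepsilon|+|\theta'-\theta|\le H^{-C}\Delta T^2\le\gamma^{1/3},\tag{6.4}$$
where $\theta=\omega t+\text{const}$. The average $\bar u=T^{-1}\int_0^Te^{i\theta}u\,dt$ belongs to $H^1(I)$ and solves
$$P(\omega)\bar u=F:=\frac1T\int_0^Te^{i\theta}f(u)\,dt-\frac1T\Big[e^{i\theta}(u_t-i\omega u+\mathcal Du)\Big]_0^T.$$

Let $\varphi_e$ be the even solution of Section 5.1 for $\mu=\omega$. We have
$$|\varphi_e|+|\varphi_e'|\le H^{-C}e^{A(y)}\qquad(y\ge0).\tag{6.5}$$
To see this, put $\mathsf k^2=\max\{|\varepsilon^2-b|,H\}$. The logarithmic derivative of $\varphi_e'^2+\mathsf k^2\varphi_e^2$ is at most
$$\frac{\varepsilon^2-b+\mathsf k^2}{\mathsf k}+|(\log\mathsf k^2)'|.$$
The first term equals $2A'$, except on an interval of length $O(1/\varepsilon)$ where it is $O(\sqrt H)$. The second has integral $O(\log(1/H))$. This proves (6.5).

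Apply Green's formula in $y$ to $\varphi_e$ and $e^{i\omega h}\bar u$. Since $\bar u\in H^1(I)$, the derivative $\partial_y\bar u=a\,\partial_r\bar u$ tends to zero along a sequence $y\to\infty$. Therefore
$$\Big|\int_0^{1/H}\varphi_ee^{i\omega h}F\,dr\Big|\le H^{-C}e^{A(\infty)}|\bar u(1/H)|.\tag{6.6}$$

We evaluate the left side using (4.7), (6.4) and (6.5).

- The boundary term in $F$ contributes at most $T^{-1}H^{-C}(e^{\eta A(\infty)}+\Delta e^{A(\infty)})\le\gamma^{1/4-10\eta}$.
- The term $f(u)$ on $y>L$ contributes at most $H^{-C}(e^{-A(L)}+\Delta^3e^{A(\infty)})=O(H^\infty)$.
- On $y\le L$, Lemma 5.1 and dominated convergence in $z$ show that $f(u)$ contributes $\varepsilon^2\big(\frac38c^3\int_0^\infty\operatorname{sech}^2z\,dz+o(1)\big)$.

So the left side of (6.6) is at least $\varepsilon^2$, and $|\bar u(1/H)|\ge\gamma^{1+o(1)}$. Moreover,
$$\frac1T\int_0^Te^{i\theta}u_t(t,1/H)\,dt=-i\omega\bar u(1/H)+O(H^{-C}\Delta/T),$$
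and the error is $O(\gamma^{1.1})$. By (2.3) and the Cauchy–Schwarz inequality,
$$\mathcal P\ge\gamma^{2+o(1)}\ge\Gamma^{1+8\eta}.$$
This completes the proof of (ii). In particular, $T_*<\infty$.

### 6.4. Conclusion of the proof of Theorem 3.1

It remains to treat $t\ge T_*$. Let
$$E^\sharp=\int_I\Big(\tfrac12(u_t+Hru_r)^2+\tfrac12u_r^2+V(u)\Big)dr.$$
As long as $\sup|u|$ is small, $E^\sharp$ is comparable to $\|\mathbf u\|_X^2$. The energy identity of (1.1) then gives $(E^\sharp)'\le-HE^\sharp+2HE$. By continuity, $E^\sharp\lesssim H^{5/14}$ for all $t\ge T_*$, and the solution is global.

The map $u\mapsto f(u)$ is compact from $H^1(I)$ to $L^2(I)$. By Lemma 2.1 and Duhamel's formula, the orbit is precompact in $X$. By (2.3), its limit set consists of small complete trajectories $\tilde u$ for which $\tilde u(t,1/H)$ is constant.

Fix $s$, and let $w(t)=\tilde u(t+s)-\tilde u(t)$. Then $|w|\lesssim(1/H-r)^{1/2}$, so $\mathsf m(y)=\sup_\tau|w(\tau,y)|$ tends to $0$ as $y\to\infty$. Also $|(\partial_\tau^2-\partial_y^2)w|\lesssim a|w|$. Integrating over characteristic rectangles that open towards $y=\infty$, we get
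$$\mathsf m(y)\le C\int_y^\infty(y'-y)\,a(y')\,\mathsf m(y')\,dy'.$$
By Gronwall's lemma $\mathsf m=0$, so $\tilde u$ is static. Then $\int_I(a\tilde u_r^2+\tilde uV'(\tilde u))\,dr=0$, and smallness forces $\tilde u=0$. This proves (iv). ∎

### 6.5. Proof of Theorem 3.2

As functions of $\varepsilon$, the term $\delta^2$ increases and $\gamma^2$ decreases. Both equal $e^{-\mathfrak L}$ at $\varepsilon_*$. Hence $\Gamma\ge e^{-\mathfrak L}$, and (ii) gives $T_*\le e^{(1+10\eta)\mathfrak L}$. After $T_*$ the energy is at most $\mathcal E(H^{5/14})\le3H^{5/14}$.

Next, $\varepsilon(0)>(1+\eta)\varepsilon_*$, because $\varepsilon_*=2^{5/6}H^{1/3}$. While $\varepsilon(t)$ lies in $[\varepsilon_*,(1+\eta)\varepsilon_*]$, assertion (ii) gives $\mathcal P\le2e^{-(1-9\eta)\mathfrak L}$. Crossing this interval requires a loss of energy of at least $\eta H^{1/3}$, and so takes longer than $e^{(1-10\eta)\mathfrak L}$. Until the crossing is complete, $E\ge\mathcal E(\varepsilon_*)\ge4H^{1/3}$. ∎

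## 7. Proof of Proposition 3.3

Analyticity was proved in Lemma 4.4. Let $f=u^3$, and look for
$$\Phi=c\sum_{j\ge0}\phi_j(\theta)\,(k^2/8)^j,\qquad\phi_0=\cos\theta.$$
Equation (2.5) becomes
$$\phi_{j-1,n}-\frac{n^2-1}8\,\phi_{j,n}=\frac83\sum_{i_1+i_2+i_3=j-1}\frac{(2i_1)!\,(2i_2)!\,(2i_3)!}{(2j)!}\,[\phi_{i_1}\phi_{i_2}\phi_{i_3}]_n.\tag{7.1}$$
The cases $j=1,2$ give
$$\phi_1=-\tfrac19\cos\theta-\tfrac13\cos3\theta,\qquad\phi_{2,3}=-\tfrac{11}{54},\qquad\phi_{2,5}=\tfrac1{54},$$
and $\phi_{2,n}=0$ for $n>5$.

Put $\tau_j=1/(2j(2j-1))$. For $j\ge3$ we have $\tau_j\le1/30$, and
$$\sum_{j\ge3}\tau_j=\log2-\tfrac7{12}<\tfrac19.$$
The right side of (7.1) is the $n$-th harmonic of $8\tau_j\phi_{j-1}\cos^2\theta+R_j$, where $R_j$ collects the triples with no index equal to $j-1$.

Let $s_i=\sum_{n\ge5}|\phi_{i,n}|$. We prove by induction that, for $i\ge1$,
$$|\phi_{i,3}|\le\tfrac13,\qquad s_i\le\tfrac1{24},\qquad|\phi_{i,1}|+s_i\le\tfrac19.$$
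Let $j\ge3$. Assume all three bounds for $i\le j-2$, and the first two for $i=j-1$.

Put $J=j-1$. The sum $R_j$ has $(J+4)(J-1)/2$ terms. In each of them the product of factorials is at most $2\,(2J-2)!$, and at least two factors have $\ell^1$ norm at most $4/9$. Hence
$$\|R_j\|_{\ell^1}\le\frac83\cdot\frac{16}{81}\cdot\frac{(J+4)(J-1)}{2J(2J-1)}\,\tau_j\le\frac{\tau_j}3.$$
The equation for $n=1$ gives
$$|\phi_{j-1,1}|\le\frac{\tau_j}{1-6\tau_j}\le\frac1{24}.$$
The equations for $n\ge5$ give
$$s_j\le\tfrac13\big((1+8\tau_j)s_{j-1}+\tau_j\big)\le\tfrac1{24}.$$
The equation for $n=3$ gives
$$|\phi_{j,3}-(1-4\tau_j)\phi_{j-1,3}|\le\tfrac59\tau_j.\tag{7.2}$$
It follows that $|\phi_{j,3}|\le\frac{11}{54}+\frac5{81}<\frac13$, which closes the induction.

The series therefore converges for $k<\sqrt8$, and by uniqueness it is the solution of (2.5). By (7.2), the sequence $\phi_{j,3}$ converges, and
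$$\lim_j\phi_{j,3}\le-\frac{11}{54}\Big(1-\frac49\Big)+\frac5{81}=-\frac{25}{486}.$$
Abel's theorem now gives
$$\mathfrak S(u^3)=\lim_{k\uparrow\sqrt8}(k^2-8)\Phi_3(k)=-8c\lim_j\phi_{j,3}>0.\qquad∎$$
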